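\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\length}{length}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}

\begin{document}

\title{The core of a geometrically non-reduced variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

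\begin{abstract}
A normal projective variety of dimension $n$ over a field of characteristic $p$ has a canonical rational fibration with geometrically integral generic fibre, whose base carries all of its geometric non-reducedness. We prove that the base is of general type if $p>\binom{n+2}{2}$, a bound which is asymptotically optimal. We also prove that a regular Fano variety of Picard rank one is geometrically reduced if $p>n(n+1)$. These results correct and extend a structure theorem of Ji and Waldron.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be the generic fibre of a fibration between normal varieties in characteristic $p>0$, and let $K$ be the function field of the base. Although $X$ is normal, $X\otimes_K\overline K$ can be non-reduced. One would like to know where this non-reducedness comes from, and how large $p$ can be when $K_X$ is not positive.

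The usual tool is the normalisation $\phi\colon Y\to X$ of $(X\otimes_KL)_{\red}$, for a purely inseparable extension $L/K$. Following work of Tate \cite{Tate} and Tanaka \cite{Tan}, Patakfalvi and Waldron \cite{PW} proved that
\[K_Y+(p-1)C\sim\phi^*K_X\]
with $C$ effective. For $K$ a function field and $L\subseteq K^{1/p}$, Ji and Waldron \cite[Theorem 1.1]{JW} promoted $C$ to a canonical linear system $\mf C$. They stated that its movable part defines the universal fibration whose generic fibre stays reduced under $L/K$. They deduced that, for generic fibres of Mori fibre spaces, this fibration has positive relative dimension when $p>2\dim X+1$ \cite[Theorem 1.5]{JW}.

These two statements fail as they stand (Examples \ref{ex:weighted} and \ref{ex:JW}). The system $\mf C$ records the tangent spaces to the fibres of $\phi$, and these do not determine the fibres. We first construct a linear system with the expected properties, over any field and in any height. We then treat all base changes at once, by means of a fibration with \emph{geometrically integral} generic fibre. Our main result is that its base is of general type in large characteristic.

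\subsection{Canonical bundle formula}

A \emph{generic curve} on a $K$-variety $U$ will mean a non-constant morphism $\Gamma\to U\otimes_K\Bbbk$ from a smooth connected projective curve over an algebraically closed field $\Bbbk\supseteq K$, such that some closed point of $\Gamma$ lies over the generic point of $U$.

\begin{theorem}\label{thm:system}
Let $X$ be a normal projective variety over a field $K=H^0(X,\mc O_X)$ of characteristic $p>0$. Let $L/K$ be any finite purely inseparable extension, let $Y$ be the normalisation of $Z=(X\otimes_KL)_{\red}$, and let $r$ be the degree of $\phi\colon Y\to X$. Then $X$ carries a canonical linear system $\mf D$ of Weil divisors such that
\[rK_Y+2\phi^*\mf D\sim r\phi^*K_X.\]
Write $\mf F$ and $\mf M$ for its fixed and movable parts, and $f_L\colon X\dashrightarrow V_L$ for the map given by $\mf M$ onto the closure of its image.
\begin{enumerate}
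\item The support of $\mf F$ is the image of the conductor divisor of $Y\to Z$. Thus $\mf F=0$ exactly when $Z$ is regular in codimension one.
\item $\mf M=0$ exactly when $X\otimes_KL$ is reduced.
\item Let $g\colon X\dashrightarrow U$ be dominant, with generic fibre $X_\eta$. Then $f_L$ factors through $g$ if and only if $X_\eta\otimes_{K(U)}K((U\otimes_KL)_{\red})$ is reduced.
\item $\mf M$ is the transform under $f_L$ of the corresponding system on the normalisation of $V_L$.
\item Suppose that $X$ is regular and that $Y$ is geometrically reduced over $L$. If $\Gamma$ is a generic curve on $X$ with $\mf M\cdot\Gamma\neq0$, then
\[\frac2r\,\mf M\cdot\Gamma\ \geq\ \frac{p}{\dim V_L}-1.\]
\end{enumerate}
\end{theorem}

In the setting of \cite{JW} we have $2\phi^*\mf D\sim r(p-1)\mf C$. Parts (1)--(4) follow quickly once $\mf D$ is defined. Part (5) is the key to our results on regular varieties.

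\subsection{The core}

The generic fibre of $f_L$ can still be geometrically non-reduced over $K(V_L)$. Iterating the construction removes this defect.

\begin{theorem}\label{thm:core}
Let $X$ be a normal projective variety over a field $K=H^0(X,\mc O_X)$ of characteristic $p>0$. There is a dominant rational map $f\colon X\dashrightarrow V$, unique up to birational equivalence of $V$, with the following properties.
\begin{enumerate}
\item The generic fibre of $f$ is geometrically integral.
\item $f$ factors through every dominant rational map from $X$ with geometrically integral generic fibre.
\item $\dim V=0$ if and only if $X$ is geometrically reduced.
\item If $m=\dim V\geq1$ and $p>\binom{m+2}{2}$, then every normal projective model of $V$ has big canonical divisor.
\end{enumerate}
\end{theorem}

We call $V$ the \emph{core} of $X$. Parts (1)--(3) translate a theorem in field theory due to Deveney and Mordeson \cite{DM77}; see also \cite{Ans}. The new statement is (4).

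\subsection{Fano varieties}

The following replaces \cite[Theorem 1.5]{JW}. It needs no hypothesis on the Picard rank, on $\mathbb Q$-factoriality or on a boundary, and one fibration serves for all field extensions.

\begin{corollary}\label{cor:fibration}
In Theorem \ref{thm:core}, let $n=\dim X\geq1$. Suppose that $K_X$ is not big and that $p>\binom{n+2}{2}$. Then $f$ has relative dimension at least one, and for every field extension $L/K$ we have, over the generic point of $V$,
\[(X\otimes_KL)_{\red}\cong X\times_V(V\otimes_KL)_{\red}.\]
\end{corollary}

A quadratic bound is necessary, even for $L=K^{1/p}$ and Picard rank one.

\begin{proposition}\label{prop:sharp}
Let $n\geq1$ and let $p\leq\binom{n+1}{2}+2$ be prime. There is a normal projective $\mathbb Q$-factorial variety $X$ of dimension $n$ over a function field $K=H^0(X,\mc O_X)$ of characteristic $p$, with $\rho(X)=1$ and $-K_X$ nef, such that $\dim V_{K^{1/p}}=\dim V=n$.
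\end{proposition}

So the bound in Theorem \ref{thm:core} and Corollary \ref{cor:fibration} is asymptotically optimal, and it is optimal in dimensions $1$, $2$, $3$ and $6$. We do not settle the primes with $\binom{n+1}{2}+2<p\leq\binom{n+2}{2}$. For a given $p$, this leaves at most one dimension undecided.

For regular varieties we can exclude geometric non-reducedness altogether.

\begin{theorem}\label{thm:regular}
Let $X$ be a regular projective variety of dimension $n$ over a field $K=H^0(X,\mc O_X)$ of characteristic $p$, with $\rho(X)=1$. Then $X$ is geometrically reduced if either
\begin{enumerate}
\item $-K_X$ is ample and $p>n(n+1)$, or
\item $K_X\equiv0$ and $p>n(n+2)$.
\end{enumerate}
In particular, a Mori fibre space of relative dimension $n$ with regular total space has reduced general fibres when $p>n(n+1)$.
\end{theorem}

For regular surfaces sharper results are known in any Picard rank: $p\geq5$ suffices if $-K_X$ is ample \cite{PW,BT}, and $p\geq7$ if it is nef \cite{WZ}. We know of no earlier bound which is polynomial in $n$. Example \ref{ex:fermat} shows that the bound in (1) cannot be lower than $p>n+1$. We do not know whether this linear bound suffices.

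\subsection{Structure of the paper}

Section \ref{sec:prelim} collects the field theory we use. The results are then proved in the following places.
\begin{itemize}
\item Theorem \ref{thm:system}(1)--(4): Section \ref{sec:cbf}.
\item Theorem \ref{thm:core}(1)--(3): Section \ref{sec:universal}.
\item Theorem \ref{thm:core}(4): Section \ref{sec:general}.
\item Theorem \ref{thm:system}(5): Section \ref{sec:movable}.
\item Corollary \ref{cor:fibration} and Theorem \ref{thm:regular}: Section \ref{sec:fano}.
\item Proposition \ref{prop:sharp}: Section \ref{sec:examples}.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Varieties are integral, separated and of finite type over a field. A Weil divisor is \emph{big} if it is $\mathbb Q$-linearly equivalent to the sum of an ample and an effective $\mathbb Q$-divisor. We write $E^{\perf}$ for the perfect closure of a field $E$, and $\Omega_R$ for $\Omega_{R/\mathbb F_p}$. Numbering in \cite{JW} refers to the arXiv version.

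\subsection{Fields of coordinates}

For a $K$-variety $X$, the scheme $X\otimes_KL$ is reduced if and only if $K(X)\otimes_KL$ is. A field extension $F/E$ is separable if and only if $F\otimes_EE^{\perf}$ is reduced.

Let $F/E$ be finitely generated and let $E\subseteq L\subseteq E^{\perf}$. Choose a basis $(e_\nu)$ of the compositum $FL$ over $F$ consisting of elements of $L$. For $x\in L$ write
\begin{equation}\label{eq:coords}
x=\sum_\nu c_\nu(x)e_\nu,\qquad c_\nu(x)\in F.
\end{equation}
The \emph{field of coordinates} of $L$ in $F$ is the subfield $E'\subseteq F$ generated over $E$ by all the $c_\nu(x)$. It is the field of definition, in the sense of Weil, of the kernel of $F\otimes_EL\to FL$. Compare the minimal forms of \cite{DM79}.

\begin{lemma}\label{lem:coords}
For an intermediate field $E\subseteq U\subseteq F$, the following are equivalent:
\begin{enumerate}
\item $F\otimes_UUL$ is reduced;
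\item $F\otimes_UUL\to FL$ is an isomorphism;
\item $U\supseteq E'$.
\end{enumerate}
In particular $E'$ does not depend on the basis, and the field of coordinates of $L$ in $E'$ is again $E'$.
\end{lemma}

\begin{proof}
The ring $F\otimes_UUL$ has a single prime ideal, with residue field $FL$. So (1) and (2) are equivalent. Condition (2) says that the $e_\nu$ span $UL$ over $U$. As $L$ spans $UL$ over $U$, this means that all $c_\nu(x)$ lie in $U$. For the last statement, note that $(e_\nu)$ is a basis of $E'L/E'$, with the same coordinates.
\end{proof}

\subsection{Extensions of height one}

\begin{lemma}[{cf.\ \cite{Eke}}]\label{lem:four}
Let $R\subseteq R'$ be regular local rings essentially of finite type over $\mathbb F_p$, with $R'^p\subseteq R$. There is an exact sequence of free $R'$-modules
\[0\to\Fr^*\Omega_{R'/R}\to\Omega_R\otimes_RR'\to\Omega_{R'}\to\Omega_{R'/R}\to0,\]
where $\Fr$ is the Frobenius of $R'$ and the first map is $dy\otimes1\mapsto d(y^p)\otimes1$.
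\end{lemma}

\begin{proof}
By \cite{KN}, $R'$ has a $p$-basis over $R$, so $R'=R[y_1,\dots,y_s]/(y_i^p-a_i)$. Hence $\Omega_{R'}$ is the direct sum of $(\Omega_R\otimes R')/\langle da_i\rangle$ and the free module on the $dy_i$. Since $\Omega_R$ and $\Omega_{R'}$ are free of the same rank, the $da_i$ are part of a basis.
\end{proof}

We also use the following form of descent. Let $G'/G$ be a finite field extension and $M$ a $G$-vector space. A subspace of $M\otimes_GG'$ which is stable under $\End_G(G')$ has the form $M'\otimes_GG'$. If $G'/G$ has a $p$-basis, then $\End_G(G')$ is generated by $G'$ and the corresponding partial derivatives.

\section{Canonical bundle formula}\label{sec:cbf}

We use the notation of Theorem \ref{thm:system}, and put $F=K(X)$, so that $K(Y)=FL$. The sheaf $\phi_*\mc O_Y$ is locally free of rank $r$ outside a subset of codimension at least two, which we may discard when computing Weil divisors.

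\begin{definition}
The linear system $\mf D$ is given by the image of
\[\textstyle\bigwedge^r_KL\longrightarrow H^0(X,\det\phi_*\mc O_Y).\]
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:system}, except for (5)]
For a Weil divisor $G$ on $Y$, the class of $\det\phi_*\mc O_Y(G)$ is $\mf D+\phi_*G$. Taking determinants in the duality isomorphism $\phi_*\omega_Y\cong(\phi_*\mc O_Y)^\vee\otimes\omega_X$ gives
\[\mf D+\phi_*K_Y\sim-\mf D+rK_X.\]
As $\phi$ is purely inseparable, $\phi^*\phi_*$ is multiplication by $r$. The formula follows.

The image of $L\otimes_K\mc O_X\to\phi_*\mc O_Y$ is $\mc O_Z$. Over the discrete valuation ring of a prime divisor $D$, the least valuation of a maximal minor of this map is the length of its cokernel. Thus
\[\mf F=\sum_D\length_{\mc O_{X,D}}(\phi_*\mc O_Y/\mc O_Z)_D\cdot D,\]
which proves (1).

Choose $e_1,\dots,e_r\in L$ as in \eqref{eq:coords}. After division by $e_1\wedge\dots\wedge e_r$, the sections defining $\mf D$ become polynomials over $K$ in the $c_\nu(x)$, and each $c_\nu(x)$ occurs among them. Hence
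\begin{equation}\label{eq:VL}
K(V_L)\text{ is the field of coordinates of $L$ in $F$.}
\end{equation}
Now (3) is Lemma \ref{lem:coords}. As $H^0(X,\mc O_X)=K$, we have $\mf M=0$ if and only if $K(V_L)=K$, so (2) is the case $U=\Spec K$. Finally, the basis and the coordinates are unchanged when $F$ is replaced by $K(V_L)$. The two movable systems in (4) are therefore given by the same space of rational functions.
\end{proof}

By construction $V_L$ lies in the Grassmannian of $r$-dimensional quotients of the $K$-vector space $L$. We write $\mc O(1)$ for the Pl\"ucker line bundle on it.

\section{The universal property}\label{sec:universal}

Let $X$ be a variety over $K$ and $F=K(X)$. Define a tower
\begin{equation}\label{eq:tower}
K=E_0\subseteq E_1\subseteq E_2\subseteq\dots\subseteq F,
\end{equation}
where $E_{i+1}$ is the field of coordinates of $E_i^{\perf}$ in $F$. The union $E_\infty$ is finitely generated over $K$, because $F$ is. So the tower stabilises.

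\begin{lemma}\label{lem:tower}
\leavevmode
\begin{enumerate}
\item $E_\infty$ is the smallest intermediate field over which $F$ is separable.
\item If $E_{i+1}/E_i$ is algebraic, then $E_{i+1}=E_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $E_{i+1}/E_i$ is algebraic, then $E_{i+1}E_i^{\perf}$ is perfect, hence equal to $E_{i+1}^{\perf}$. So $F/E_{i+1}$ is separable by Lemma \ref{lem:coords}. This applies in particular once the tower has stabilised. Conversely, suppose that $F/U$ is separable and $U\supseteq E_i$. Then $F\otimes_UUE_i^{\perf}$ is reduced, so $U\supseteq E_{i+1}$. Both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}(1)--(3)]
Let $K(V)$ be the algebraic closure of $E_\infty$ in $F$. It is separable over $E_\infty$, so $F/K(V)$ is still separable. A map $X\dashrightarrow U$ has geometrically integral generic fibre exactly when $F/K(U)$ is separable and $K(U)$ is algebraically closed in $F$. By Lemma \ref{lem:tower}, $K(V)$ is the smallest intermediate field with these two properties. This gives (1), (2) and uniqueness. It also gives (3), as $K$ is algebraically closed in $F$.
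\end{proof}

\begin{definition}
A variety of positive dimension is \emph{totally non-reduced} if it has no dominant rational map whose generic fibre is geometrically reduced of positive dimension. Equivalently, $F/E_\infty$ is algebraic.
\end{definition}

A core of positive dimension is totally non-reduced. Indeed, if $K(V)/U$ is separable then so is $F/U$, and hence $U\supseteq E_\infty$.

\section{The canonical divisor of the core}\label{sec:general}

By the last observation, Theorem \ref{thm:core}(4) follows from the next statement.

\begin{theorem}\label{thm:big}
Let $X$ be a totally non-reduced normal projective variety of dimension $n$ over a field $K$ of characteristic $p>\binom{n+2}{2}$. Then $K_X$ is big.
\end{theorem}

We split the degree of the absolute cotangent sheaf into a positive and a negative part, and follow both along \eqref{eq:tower}. A step of transcendence degree $m$ increases the negative part by at most $\binom{m+2}{2}/p$ times the positive part.

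\subsection{Notational conventions}

Write $X=X_0\otimes_{K_0}K$, with $K_0$ finitely generated over $\mathbb F_p$ and $X_0$ projective. Then $X_0$ is a normal variety by faithful flatness. It is totally non-reduced, since a map with geometrically reduced generic fibre keeps this property after base change to $K$. If $K_{X_0}$ is big then so is $K_X$. We may therefore assume that $K$ is finitely generated over $\mathbb F_p$. For the rest of the section we suppose that $K_X$ is not big.

\begin{lemma}
There is a non-zero linear map $\ell\colon\mathrm{Cl}(X)_{\mathbb Q}\to\mathbb R$ which is non-negative on effective divisors and has $\ell(K_X)\leq0$.
\end{lemma}

\begin{proof}
Fix an ample divisor $H$. Let $\lambda(D)$ be the infimum of the $t\in\mathbb Q$ for which the class $tH-D$ is effective. Intersecting with $H^{n-1}$ shows that $\lambda$ is finite and that $\lambda(\pm H)=\pm1$. It is sublinear, and $\lambda(-K_X)\geq0$ since $K_X$ is not big. The Hahn--Banach theorem gives a linear $\ell\leq\lambda$ with $\ell(-K_X)=\lambda(-K_X)$. Then $\ell(H)=1$, and $\ell(-D)\leq\lambda(-D)\leq0$ for effective $D$.
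\end{proof}

The valuation $v$ of a prime divisor $D\subset X$ extends uniquely to $F^{\perf}$. Let $\mc O_v\subset F^{\perf}$ be its ring, and put $w_v=\ell(D)\geq0$. Then $\sum_vw_v\,v(x)=0$ for every non-zero $x\in F^{\perf}$. It follows that
\[\kappa=\bigcap_{w_v>0}\mc O_v\]
is a field. It is algebraically closed in $F^{\perf}$, and it contains $K$ but not $F$.

\subsection{Bundles and their degrees}

A \emph{bundle} $\mc E$ will be a finite-dimensional $F^{\perf}$-vector space together with a free $\mc O_v$-submodule $\mc E_v$ of full rank for each $v$, such that some basis generates almost all the $\mc E_v$. A morphism is a linear map preserving these lattices. The words injective and surjective refer to the vector spaces, whereas exact sequences are exact on each lattice.

Finitely generated torsion-free $\mc O_v$-modules are free. So every subspace defines a sub-bundle and a quotient bundle, by taking intersections and images of lattices. In rank one, put $\deg\mc E=\sum_vw_v\,v(s/s_v)$, where $s\neq0$ and $s_v$ generates $\mc E_v$. In general put $\deg\mc E=\deg\det\mc E$. The degree is additive in exact sequences, and a bijective morphism $\mc E'\to\mc E$ gives $\deg\mc E'\leq\deg\mc E$.

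For a complete flag in $\mc E$, let $d_i$ be the degrees of its successive quotients, and put $d_i^\pm=\max(\pm d_i,0)$. Taking infima over all complete flags, define
\[\deg^\pm\mc E=\inf\sum_id_i^\pm,\qquad\mu^-(\mc E)=\inf\max_id_i^-.\]
These are zero for $\mc E=0$. We have
\[\deg\mc E=\deg^+\mc E-\deg^-\mc E,\qquad\deg^+\mc E=\deg^-\mc E^\vee,\]
\[\mu^-(\mc E)\leq\deg^-\mc E\leq\rank(\mc E)\,\mu^-(\mc E).\]
As Frobenius is an automorphism of $F^{\perf}$, the pullback $\Fr^*$ multiplies all these numbers by $p$.

\begin{lemma}\label{lem:flags}
\leavevmode
\begin{enumerate}
\item If $\mc E\to\mc H$ is surjective, then $\deg^-\mc H\leq\deg^-\mc E$ and $\mu^-(\mc H)\leq\mu^-(\mc E)$. If it is injective, then $\deg^+\mc E\leq\deg^+\mc H$.
\item If $0\to\mc K\to\mc E\to\mc I\to0$ is exact, then $\mu^-(\mc E)\leq\max(\mu^-(\mc K),\mu^-(\mc I))$, and
\[\deg^-\mc E\leq\deg^-\mc K+\deg^-\mc I,\qquad\deg^-\mc K\leq\deg^-\mc E+\deg\mc I.\]
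\item $\mu^-(\mc E\otimes\mc H)\leq\mu^-(\mc E)+\mu^-(\mc H)$.
\item Let $\mc E'\to\mc E$ be bijective, and let $B$ be a subspace, with associated sub-bundles $B\cap\mc E'$ and $B\cap\mc E$. Then
\[\mu^-(B\cap\mc E')\leq\mu^-(B\cap\mc E)+\deg\mc E-\deg\mc E'.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the image of a flag. Each of its non-zero quotients receives a non-zero morphism from the corresponding quotient of the original flag. The injective case is dual.

The first two claims of (2) follow by concatenating flags. The third is a rewriting of $\deg^+\mc K\leq\deg^+\mc E$. For (3), use the lexicographic flag.

For (4), extend a flag of $B$ to the whole space. On passing from $\mc E$ to $\mc E'$, the degrees of its quotients drop by non-negative amounts whose sum is $\deg\mc E-\deg\mc E'$.
\end{proof}

Let $K\subseteq E\subset F^{\perf}$ be a finitely generated field. By Abhyankar's inequality, the restriction of $v$ to $E$ is trivial or divisorial over $K$. So $R_v=\mc O_v\cap E$ is a regular local ring essentially of finite type over $\mathbb F_p$ \cite[VI, \S14]{ZS}. Define
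\[\Omega(E)=\Omega_E\otimes_EF^{\perf},\qquad\Omega(E)_v=\Omega_{R_v}\otimes_{R_v}\mc O_v.\]
This is a bundle: by generic flatness, almost all the $R_v$ are local rings of one regular model of $E$ on which $\Omega$ is free. Inclusions of fields induce morphisms, and
\[\Fr^*\Omega(E^{1/p})\cong\Omega(E),\qquad\deg\Omega(F)=\ell(K_X).\]
If $G\subseteq G'$ are two such fields with $G'^p\subseteq G$, Lemma \ref{lem:four} gives exact sequences
\begin{equation}\label{eq:two}
0\to\Fr^*\mc H\to\Omega(G)\to\mc N\to0,\qquad0\to\mc N\to\Omega(G')\to\mc H\to0,
\end{equation}
where $\mc H$ is the bundle of differentials of $G'/G$.

\subsection{One step of the tower}

\begin{proposition}\label{prop:step}
Let $K\subseteq E\subseteq F$, and let $E'$ be the field of coordinates of $E^{\perf}$ in $F$. Put $m=\trdeg(E'/E)$ and $a=\deg^-\Omega(E)$. There are a sub-bundle $\mc Z\subseteq\Omega(E')$ and a real number $\gamma\geq0$ such that:
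\begin{enumerate}
\item $\mc Z\to\Omega(F)$ is injective;
\item $\deg\mc Z\geq(p-1)\gamma-a$ and $\deg^-\mc Z\leq a+\gamma$;
\item $\deg^-(\Omega(E')/\mc Z)\leq\bigl(\binom{m+2}{2}-1\bigr)\gamma$;
\item if $E\subseteq\kappa$ and $E'\not\subseteq\kappa$, then $a=0$ and $\gamma>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $L_j=E^{1/p^j}$ and $G_j=E'L_j$. For $j\geq1$, choose a $p$-basis $b_j\subset L_j$ of $G_j/G_{j-1}$. The monomials $b_j^\nu$ with exponents less than $p$ form a basis of $G_j/G_{j-1}$, and their products form a basis of $E'E^{\perf}/E'$.

For $N\geq1$, put $\Sigma_N=L_N$, and let $\Sigma_{j-1}\subseteq G_{j-1}$ be the set of coordinates of elements of $\Sigma_j$ in the basis $(b_j^\nu)$. We fix $N$ so large that $FL_N/L_N$ is separable and $E'=E(\Sigma_0)$. The latter is possible by Lemma \ref{lem:coords}.

Let $\mc H_j$ and $\mc N_j$ be the bundles of \eqref{eq:two} for $G_j/G_{j-1}$. The space
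\[Q=\Omega_{G_N/L_N}\otimes_{G_N}F^{\perf}\]
has dimension $m$, and $\Omega(G_j)\to Q$ is surjective for $0\leq j\leq N$. Let $\mc Z_j$ be its kernel, and set
\[\mc Q_j=\Omega(G_j)/\mc Z_j,\qquad\mc K_j=\mc Z_j\cap\mc N_j,\qquad\mc I_j=\mc Z_j/\mc K_j,\]
the last two for $j\geq1$. All the $\mc Q_j$ have underlying space $Q$. We have $\mc Q_{j-1}=\mc N_j/\mc K_j$ and an exact sequence
\begin{equation}\label{eq:Z}
0\to\Fr^*\mc H_j\to\mc Z_{j-1}\to\mc K_j\to0.
\end{equation}
Define
\[\mc Z=\mc Z_0,\qquad\gamma_j=\deg\mc H_j+\frac a{p^j},\qquad\gamma_{\geq j}=\sum_{l=j}^N\gamma_l,\qquad\gamma=\gamma_{\geq1}.\]

\textbf{Step 1:} Proof of (1).

We show that $\mc Z_j\to\Omega(FL_j)$ is injective, by descending induction on $j$. The space $\mc Z_N$ is the image of $\Omega(L_N)$, so the case $j=N$ follows from the separability of $FL_N/L_N$. By Lemma \ref{lem:coords} we have $FL_j=F\otimes_{E'}G_j$, so $b_j$ is also a $p$-basis of $FL_j/FL_{j-1}$. By Lemma \ref{lem:four}, the basis $d(b_j^p)$ of $\Fr^*\mc H_j$ therefore stays independent in $\Omega(FL_{j-1})$. The inductive step now follows from \eqref{eq:Z}.

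\textbf{Step 2:} Proof of (2).

The morphism $\Omega(L_j)\to\Omega(G_j)$ lands in $\mc Z_j$, and its composite to $\mc H_j$ is surjective. So $\mc I_j\to\mc H_j$ is bijective, and both bundles receive surjections from $\Omega(L_j)$. As $\deg^-\Omega(L_j)=a/p^j$, we get
\[\deg^-\mc H_j\leq a/p^j,\qquad-a/p^j\leq\deg\mc I_j\leq\deg\mc H_j.\]
Hence $\gamma_j\geq0$, and
\begin{gather}
\mu^-(\mc H_j^\vee)\leq\deg^+\mc H_j\leq\gamma_j,\label{eq:H}\\
\deg\mc Q_j-\deg\mc Q_{j-1}=\deg\mc H_j-\deg\mc I_j\leq\gamma_j.\label{eq:Q}
\end{gather}

We claim that $\deg^-\mc Z_j\leq a/p^j+\gamma_{\geq j+1}$. This holds for $j=N$. If it holds for some $j\geq1$, then Lemma \ref{lem:flags}(2) gives
\begin{equation}\label{eq:K}
\deg^-\mc K_j\leq\deg^-\mc Z_j+\deg\mc I_j\leq\gamma_{\geq j},
\end{equation}
and \eqref{eq:Z} gives the claim for $j-1$. Thus $\deg^-\mc Z\leq a+\gamma$.

Also $\deg\mc Z_{j-1}\geq\deg\mc Z_j+(p-1)\deg\mc H_j$ by \eqref{eq:Z}. Summing over $j$,
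\[\deg\mc Z\geq-\frac a{p^N}+(p-1)\sum_{j=1}^N\Bigl(\gamma_j-\frac a{p^j}\Bigr)=(p-1)\gamma-a.\]

\textbf{Step 3:} A filtration of $Q$.

We use second fundamental forms, much as one does to bound the instability of Frobenius pullbacks \cite{Lan}. We enlarge a subspace $B\subseteq Q$, starting from $B=0$, while an index $j$ descends from $N$ to $0$. Write $B^{(j)}$ for the preimage of $B$ in $\Omega(G_j)$. We maintain the following condition, which holds at the start:
\begin{equation}\label{eq:invariant}
B^{(j)}\text{ is defined over $G_j$ and contains }d\Sigma_j.
\end{equation}

Let $j\geq1$, and let $\mc B$ be the sub-bundle $B^{(j)}\cap\mc N_j$. As $db_j\subset\mc Z_j$, we have $B^{(j)}=\mc B\oplus\langle db_j\rangle$ as vector spaces. The $G_j$-structure on $\mc N_j$ is $M\otimes_{G_{j-1}}G_j$, where $M=\Omega_{G_{j-1}}/\langle d(b_j^p)\rangle$. A derivation $\xi$ of $G_j/G_{j-1}$ acts on it as $1\otimes\xi$. By the Leibniz rule, this induces a linear map
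\begin{equation}\label{eq:sff}
\mc B\otimes\mc H_j^\vee\longrightarrow\mc N_j/\mc B=\mc Q_{j-1}/(B\cap\mc Q_{j-1})
\end{equation}
defined over $G_j$. It is a morphism of bundles, because the lattices of $\mc N_j$ are extended from $M$, and those of $\mc H_j^\vee$ are spanned by derivations of $\mc O_v\cap G_j$ over $\mc O_v\cap G_{j-1}$.

If \eqref{eq:sff} is non-zero, we enlarge $B$ by its image and keep $j$. This preserves \eqref{eq:invariant}.

If it is zero, we keep $B$ and replace $j$ by $j-1$. In this case $\mc B$ descends to a subspace $M'\subseteq M$, so $B^{(j-1)}$ is defined over $G_{j-1}$. For $x=\sum_\nu c_\nu b_j^\nu\in\Sigma_j$, the component of $dx$ in $\mc B$ is $\sum_\nu dc_\nu\otimes b_j^\nu$. So each $dc_\nu$ lies in $M'$, and \eqref{eq:invariant} holds for $j-1$.

When $j=0$, the space $B^{(0)}$ contains $dE$ and $d\Sigma_0$. As $E'=E(\Sigma_0)$, this forces $B=Q$. We have obtained a filtration $0=B_0\subsetneq B_1\subsetneq\dots\subsetneq B_s=Q$.

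\textbf{Step 4:} Proof of (3).

Let $j_t$ be the value of the index when $B_t$ was formed, so that $N=j_0\geq j_1\geq\dots\geq j_s\geq1$. We claim that
\begin{equation}\label{eq:slope}
\mu^-(B_t\cap\mc Q_{j-1})\leq t\gamma+\gamma_{\geq j}\qquad\text{for }1\leq j\leq j_t.
\end{equation}
This is clear for $t=0$. Suppose it holds for $t-1$, and take $j=j_t$. The bundle $\mc B$ used to form $B_t$ is an extension of $B_{t-1}\cap\mc Q_{j-1}$ by $\mc K_j$. So \eqref{eq:K} gives $\mu^-(\mc B)\leq(t-1)\gamma+\gamma_{\geq j}$. By \eqref{eq:H} and Lemma \ref{lem:flags}(3),
\[\mu^-(\mc B\otimes\mc H_j^\vee)\leq t\gamma+\gamma_{\geq j}.\]
This bundle surjects onto $(B_t\cap\mc Q_{j-1})/(B_{t-1}\cap\mc Q_{j-1})$, which proves \eqref{eq:slope} for $j=j_t$. The smaller values of $j$ follow from \eqref{eq:Q} and Lemma \ref{lem:flags}(4).

Taking $j=1$, we see that the $t$-th graded piece of $\mc Q_0$ has $\mu^-\leq(t+1)\gamma$. Therefore
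\[\deg^-\mc Q_0\leq\sum_{t=1}^s\dim(B_t/B_{t-1})\,(t+1)\gamma\leq\bigl(2+3+\dots+(m+1)\bigr)\gamma.\]

\textbf{Step 5:} Proof of (4).

Suppose $E\subseteq\kappa$. A basis of $\Omega_E$ generates $\Omega(E)_v$ whenever $w_v>0$, so $a=0$. Suppose also that $\gamma=0$, so that $\deg\mc H_j=0$ for $1\leq j\leq N$. As $b_j\subset L_j\subseteq\kappa$, the forms $db_j$ lie in $\mc H_{j,v}$ whenever $w_v>0$. Since the degree is zero, they form a basis of each of these lattices. So the partial derivatives with respect to $b_j$ preserve $\kappa\cap G_j$.

The coordinates of $x\in G_j$ are polynomials over $\mathbb F_p$ in $b_j$ and the iterated derivatives of $x$. Hence $\Sigma_j\subseteq\kappa$ implies $\Sigma_{j-1}\subseteq\kappa$, and we conclude that $E'\subseteq\kappa$.
\end{proof}

\subsection{Conclusion of the proof}

It remains to deal with a finite extension at the top of the tower, which may be inseparable.

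\begin{lemma}\label{lem:finite}
Let $K\subseteq E\subseteq F$ with $F/E$ finite. Let $\mc Z\to\Omega(E)$ be a morphism whose composite to $\Omega(F)$ is injective. Then
\[\deg\Omega(F)\geq\deg^+\mc Z-\deg^-\Omega(E).\]
\end{lemma}

\begin{proof}
Call the right-hand side $\delta$. By Lemma \ref{lem:flags}(1), a bundle which receives a surjection from $\Omega(E)$ and an injection from $\mc Z$ has degree at least $\delta$.

Put $F_e=EF^{p^e}$. The observation applies to $\Omega(F_e)$ for $e\gg0$, when $F_e/E$ is separable. It also applies to the bundle $\mc N$ of \eqref{eq:two} for $F_e/F_{e+1}$, which is spanned by $dE$ because $F_{e+1}=EF_e^p$. Eliminating $\deg\mc H$ from \eqref{eq:two} gives
\[p\deg\Omega(F_e)=(p-1)\deg\mc N+\deg\Omega(F_{e+1}).\]
So $\deg\Omega(F_e)\geq\delta$ for all $e\geq0$, by descending induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:big}]
Let $k$ be the first index in \eqref{eq:tower} for which $F/E_k$ is algebraic. For $i<k$ put $m_i=\trdeg(E_{i+1}/E_i)$. Then $m_i\geq1$ by Lemma \ref{lem:tower}(2), and $\sum m_i=n$. Put $N_i=\binom{m_i+2}{2}$. From the identity $\binom{u+u'+2}{2}-\binom{u+2}{2}-\binom{u'+2}{2}=uu'-1$ we get
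\[\sum_{i<k}N_i\leq\binom{n+2}{2}<p.\]

Let $a_i=\deg^-\Omega(E_i)$. Then $a_0=0$, as $K\subseteq\kappa$. For $i<k$, now write $\mc Z_i$ and $\gamma_i$ for the bundle and the number which Proposition \ref{prop:step} attaches to $E_i$, and put
\[P=\max_{i<k}\deg^+\mc Z_i.\]
Since $\kappa$ is algebraically closed in $F^{\perf}$ and does not contain $F$, it does not contain $E_k$. So part (4) of the proposition applies to some $i<k$, and part (2) then gives $P>0$.

Put $x_i=\deg^-\mc Z_i-a_i$. Part (2) gives $x_i\leq\gamma_i$ and $(p-1)\gamma_i+x_i\leq P$. By part (3),
\begin{align*}
a_{i+1}-a_i&\leq x_i+(N_i-1)\gamma_i\\
&=\frac{N_i}p\bigl((p-1)\gamma_i+x_i\bigr)-\Bigl(1-\frac{N_i}p\Bigr)(\gamma_i-x_i)\ \leq\ \frac{N_i}pP.
\end{align*}
Summing gives $a_k<P$. Apply Lemma \ref{lem:finite} to $E_k$ and to a bundle $\mc Z_i$ attaining the maximum. We obtain
\[\ell(K_X)=\deg\Omega(F)\geq P-a_k>0,\]
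which contradicts the choice of $\ell$.
\end{proof}

\section{The movable part of the linear system}\label{sec:movable}

We return to the notation of Section \ref{sec:cbf}, with $K$ arbitrary. Assume that $Y$ is geometrically reduced over $L$. Put $E=K(V_L)$ and $m=\dim V_L$; we may assume $m\geq1$. The extension $EL/L$ is separable, since $FL/L$ is. Let $\Bbbk\supseteq K$ be algebraically closed.

\subsection{Curves on the base}

\begin{lemma}\label{lem:rank}
Let $y\colon E\to\Bbbk$ be a $K$-embedding, and let $\eta\colon E\to\Bbbk$ be a non-zero $K$-derivation along $y$. Put $A=EL\otimes_E\Bbbk$. There is $x\in L$ such that the element $\psi_0=\sum_\nu e_\nu\otimes\eta(c_\nu(x))$ satisfies
\[\dim_\Bbbk\psi_0^iA\geq r\,(1-im/p)\qquad\text{for all }i\geq1.\]
\end{lemma}

\begin{proof}
Choose a power $q\geq p$ of $p$ with $L\subseteq K^{1/q}$. Then $EL$ lies in a field $G=E(t_1,\dots,t_d)$, where the $t_h^q$ are part of a $p$-basis of $E$. Let $\partial^{(\alpha)}$, for $0\leq\alpha_h<q$, be the Hasse derivatives of $G/E$ with respect to the $t_h$. They form a $G$-basis of $\End_E(G)$. They are generated by those with $|\alpha|\leq q/p$, as these include the derivatives of order $1,p,\dots,q/p$ in each variable. We let them act on the second factor of $W=\Omega_{E/K}\otimes_EG$.

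For $x\in L$ put $\theta_x=\sum_\nu dc_\nu(x)\otimes e_\nu\in W$. The kernel of $E\otimes_KL\to EL$ is spanned by the relations \eqref{eq:coords}. By the conormal sequence, the $\theta_x$ span a $G$-subspace of codimension $\dim\Omega_{EL/L}=m$.

Let $W_l$ be the $G$-span of the $\partial^{(\alpha)}\theta_x$ with $x\in L$ and $|\alpha|\leq lq/p$. Then $W_l=W_{l+1}$ for some $l\leq m$. By the Leibniz rule, $\partial^{(\alpha)}W_l\subseteq W_{l+1}$ for $|\alpha|\leq q/p$. So this $W_l$ is stable under $\End_E(G)$, and hence contains every $dc_\nu(x)$. By \eqref{eq:VL} we conclude that $W_m=W$.

Extend $y$ to $G$. The Taylor expansion $g\otimes1\mapsto\sum_\alpha y(\partial^{(\alpha)}g)\epsilon^\alpha$ identifies
\[A'=G\otimes_E\Bbbk\cong\Bbbk[\epsilon_1,\dots,\epsilon_d]/(\epsilon_1^q,\dots,\epsilon_d^q).\]
The coefficient of $\epsilon^\alpha$ in $\psi_0$ is $(\eta\otimes y)(\partial^{(\alpha)}\theta_x)$. As $W_m=W$, we can choose $x$ so that $\psi_0$ contains a monomial of degree at most $mq/p$.

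Let $\epsilon^\alpha$ be the least monomial of $\psi_0$ in the degree-lexicographic order. If all entries of $i\alpha+\beta$ are less than $q$, then the least monomial of $\psi_0^i\epsilon^\beta$ is $\epsilon^{i\alpha+\beta}$. Hence
\[\frac{\dim\psi_0^iA'}{\dim A'}\geq\prod_h\max\Bigl(0,1-\frac{i\alpha_h}q\Bigr)\geq1-\frac{i|\alpha|}q\geq1-\frac{im}p.\]
Since $A'$ is free over $A$, the left-hand side equals $\dim(\psi_0^iA)/r$.
\end{proof}

\begin{proposition}\label{prop:base}
Every generic curve $u\colon T\to V_L\otimes_K\Bbbk$ satisfies
\[\deg u^*\mc O(1)\geq\frac r2\Bigl(\frac pm-1\Bigr).\]
\end{proposition}

\begin{proof}
Let $t\in T$ be a closed point over the generic point of $V_L$, with local parameter $z$. We have $u^*\colon E\to\mc O_{T,t}$, with reduction $y\colon E\to\Bbbk$. As $u$ is not constant, there is a largest $a\geq1$ with $u^*\equiv y\pmod{z^a}$. The coefficient of $z^a$ in $u^*$ is a non-zero $K$-derivation $\eta$. Take $x$ and $\psi_0$ from Lemma \ref{lem:rank}.

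Let $L\otimes_K\mc O_T\to\mc A$ be the pullback of the universal quotient, so that $\det\mc A=u^*\mc O(1)$. Its stalk at $t$ is the map of algebras $L\otimes_K\mc O_{T,t}\to EL\otimes_E\mc O_{T,t}$. The global section
\[h=x\otimes1-\sum_\nu e_\nu\otimes y(c_\nu(x))\in L\otimes_K\Bbbk\]
maps to $z^a\psi\in\mc A_t$, where $\psi$ reduces to $\psi_0$. So the rank $r_i$ of $\psi^i\mc A_t$ is at least $r(1-im/p)$.

Put $I=\lfloor p/m\rfloor$, and filter the generic fibre of $\mc A$ by the ideals generated by $\psi^i$ for $0\leq i\leq I$. Choose an adapted basis consisting of global sections $h^il$ with $l\in L$. For each $i\leq I$, exactly $r_i$ of them have exponent at least $i$. Their wedge product is a non-zero section of $\det\mc A$ which vanishes at $t$ to order at least
\[\sum_{i=1}^Ir_i\geq r\sum_{i=1}^I\Bigl(1-\frac{im}p\Bigr)=\frac r2\Bigl(\frac pm-1+\frac mp\,\vartheta(1-\vartheta)\Bigr),\]
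where $\vartheta=p/m-I\in[0,1)$.
\end{proof}

\subsection{Curves through the base locus}

A curve on $X$ may be contracted by $f_L$ and still meet the base locus of $\mf M$. When $X$ is regular, such an intersection produces a generic curve on $V_L$.

\begin{proof}[Proof of Theorem \ref{thm:system}(5)]
Let $\mf b$ be the base ideal of $\mf M$, and let $u\colon\Gamma\to V_L\otimes_K\Bbbk$ be induced by $f_L$. Then
\[\mf M\cdot\Gamma=\deg u^*\mc O(1)+\sum_{t\in\Gamma}\ord_t\mf b.\]
If $u$ is not constant, we apply Proposition \ref{prop:base}. So suppose that $u$ is constant, with value $y$ lying over the generic point of $V_L$. Choose $t$ with $\ord_t\mf b>0$, and let $R$ be the local ring of $X$ at the image of $t$. The curve gives a local homomorphism $R\to\Bbbk[[z]]$.

Let $s_0,\dots,s_l\in R$ be the generators of $\mf b$ which define $f_L$, numbered so that the coordinate $y_0$ is non-zero. As $\mf b$ has height at least two, $R/(s_0)$ has a one-dimensional quotient domain in which $\mf b$ is non-zero. Normalising, completing and extending the residue field, we obtain a second local homomorphism $R\to\Bbbk[[w]]$ with the same reduction $R\to\Bbbk$. The limit $y'$ of $f_L$ along this arc has $y'_0=0$, so $y'\neq y$.

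The two arcs define a homomorphism $R\to\Bbbk[[z,w]]/(zw)$. Since $R$ is regular, it is formally smooth over $\mathbb F_p$ for the topology of its maximal ideal \cite[\S28]{Mat}. So the homomorphism lifts to $\Bbbk[[z,w]]$. Let $\pi\colon S\to\Spec\Bbbk[[z,w]]$ be a sequence of point blow-ups such that $\mf b\mc O_S=\mc O_S(-G)$ is invertible. We obtain a morphism $S\to V_L$, and an exceptional curve $T_i\cong\mathbb P^1_\Bbbk$ has degree $-G\cdot T_i\geq0$ with respect to $\mc O(1)$.

The exceptional locus is connected, and its image in $V_L\otimes_K\Bbbk$ contains $y$ and $y'$. So some exceptional curve, say $T_1$, is not contracted and has $y$ in its image. This is a generic curve on $V_L$.

Write $\pi^*\{w=0\}=\Gamma'+\sum a_iT_i$, where $\Gamma'$ is the strict transform and $a_i\geq1$. Write $G=\pi^*\pi_*G+G'$ with $G'$ exceptional. Since $\pi_*G$ is effective and does not contain $\{w=0\}$,
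\[\ord_t\mf b=G\cdot\Gamma'\geq G'\cdot\Gamma'=\sum_ia_i(-G\cdot T_i)\geq-G\cdot T_1.\]
We conclude by applying Proposition \ref{prop:base} to $T_1$.
\end{proof}

\section{Fano varieties}\label{sec:fano}

\begin{proof}[Proof of Corollary \ref{cor:fibration}]
If $\dim V=n$, then $f$ is birational by Theorem \ref{thm:core}(1). Then $X$ is a model of $V$, and $K_X$ is big by Theorem \ref{thm:core}(4). So $\dim V<n$. The generic fibre of $f$ is geometrically integral, so its base change to the function field of $(V\otimes_KL)_{\red}$ is reduced. This gives the isomorphism.
\end{proof}

We use the bend and break theorem of Miyaoka and Mori \cite{MM}, with the optimal constant found by Jovinelly, Lehmann and Riedl.

\begin{theorem}[{\cite[Theorem 1.1]{JLR}}]\label{thm:bb}
Let $Y$ be a projective variety of dimension $n$ over an algebraically closed field, and let $H$ be a nef $\mathbb Q$-Cartier divisor. Let $C$ be an irreducible curve in the smooth locus of $Y$ with $K_Y\cdot C<0$. Then every closed point of $C$ lies on a rational curve $\Gamma$ with
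\[H\cdot\Gamma\leq(n+1)\frac{H\cdot C}{-K_Y\cdot C}.\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
Suppose that $X$ is geometrically non-reduced. Choose a finite purely inseparable extension $L/K$ such that the normalisation $Y$ of $(X\otimes_KL)_{\red}$ is geometrically normal over $L$ \cite[Lemma 2.4]{JW}. By Theorem \ref{thm:system}(2) we have $\mf M\neq0$. As $X$ is regular and $\rho(X)=1$, the class of $\mf M$ is ample and that of $\mf F$ is nef. Hence
\[-K_Y\sim_{\mathbb Q}\phi^*\bigl(-K_X+\tfrac2r(\mf F+\mf M)\bigr)\]
is $\mathbb Q$-Cartier and ample.

Let $\Bbbk$ be an algebraic closure of $K(Y)$. The normal variety $Y\otimes_L\Bbbk$ has a smooth closed point lying over the generic point of $X$. A general complete intersection curve through this point lies in the smooth locus. Theorem \ref{thm:bb} with $H=-K_Y$ gives a rational curve through the point whose normalisation $\Gamma$ satisfies $-K_Y\cdot\Gamma\leq n+1$.

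Now $\Gamma$ is a generic curve on $X$ with $\mf M\cdot\Gamma>0$. By Theorem \ref{thm:system}(5),
\[n+1\geq-K_X\cdot\Gamma+\frac pn-1.\]
So $p\leq n(n+2)$. If $-K_X$ is ample, then $-K_X\cdot\Gamma$ is a positive integer, and $p\leq n(n+1)$.
\end{proof}

\section{Examples}\label{sec:examples}

Throughout this section $k$ is a perfect field of characteristic $p$ and $L=K^{1/p}$. The first two examples together prove Proposition \ref{prop:sharp}. In both of them $\mathrm{Cl}(Y)_{\mathbb Q}\cong\mathbb Q$. As $\phi$ is purely inseparable, the same holds for $X$, so $X$ is $\mathbb Q$-factorial with $\rho(X)=1$. Note also that $\dim V\geq\dim V_L$, by Theorem \ref{thm:system}(3).

\begin{example}\label{ex:fermat}
For $p\leq n+2$ we take the well-known regular hypersurface
\[X=\{s_0x_0^p+\dots+s_nx_n^p+x_{n+1}^p=0\}\subset\mathbb P^{n+1}_K,\qquad K=k(s_0,\dots,s_n).\]
Here $Y\cong\mathbb P^n_L$ and $\omega_X=\mc O_X(p-n-2)$. On the chart $x_0=1$, the field $F=k(s_1,\dots,s_n,x_1,\dots,x_{n+1})$ is purely transcendental over $k$. So $s_1^{1/p},\dots,s_n^{1/p}$ is a $p$-basis of $FL/F$. The relation
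\[s_0^{1/p}=-x_{n+1}-\sum_{i=1}^nx_is_i^{1/p}\]
shows that $K(V_L)=F$.
\end{example}

\begin{example}\label{ex:weighted}
Let $p\geq n+1$, $L=k(\sigma,\tau)$ and $K=L^p$. Put
\[Y=\Proj L[x_0,\dots,x_n]=\mathbb P_L(1,1,2,\dots,n),\]
where $\deg x_0=1$ and $\deg x_i=i$ for $i\geq1$. Consider the derivation of degree one
\[D=x_0\frac{\partial}{\partial\sigma}+x_1\frac{\partial}{\partial\tau}+\sum_{i=1}^{n-1}x_{i+1}\frac{\partial}{\partial x_i}.\]
This is a linear $\alpha_p$-action of the kind studied in \cite{TY,PY}. The bound on $p$ which appears below is the condition found in \cite{PY} for the corresponding affine quotient to be log canonical.

Put $g_i=x_i/x_0^i$ and $\partial=D/x_0$. On $K(Y)=L(g_1,\dots,g_n)$ we have
\[\partial\sigma=1,\qquad\partial^i\tau=g_i\quad(1\leq i\leq n),\qquad\partial g_n=0,\]
so $\partial^p=0$. Let $F=\ker\partial$, and let $\phi\colon Y\to X$ be the quotient, with structure sheaf $\mc O_Y\cap F$. Then $X$ is normal and projective over $K$. Since $\partial$ restricts to $\partial/\partial\sigma+g_1\,\partial/\partial\tau$ on $L$, we have $H^0(X,\mc O_X)=L\cap F=K$.

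The powers $1,\sigma,\dots,\sigma^{p-1}$ form a basis of $K(Y)/F$. In particular $Y$ is the normalisation of $(X\otimes_KL)_{\red}$. Write $\tau=\sum_ic_i\sigma^i$ with $c_i\in F$. Then $g_j=\partial^j\tau$ lies in $L(c_0,\dots,c_{p-1})$ for every $j$. By \eqref{eq:VL}, we get $\dim V_L=n$.

The smooth charts $x_0\neq0$ and $x_1\neq0$ cover $Y$ in codimension one. On them $\Omega_{Y/X}^\vee$ is generated by $D/x_0$ and $D/x_1$, since these send $\sigma$ and $\tau$ respectively to $1$. So $\Omega_{Y/X}^\vee\cong\mc O_Y(-1)$, and Lemma \ref{lem:four} gives
\[\phi^*K_X\sim K_Y+(p-1)\{x_0=0\}\sim\Bigl(p-2-\tbinom{n+1}2\Bigr)\{x_0=0\}.\]
Thus $-K_X$ is nef for $p\leq\binom{n+1}2+2$. This completes the proof of Proposition \ref{prop:sharp}.
\end{example}

\begin{example}\label{ex:JW}
We compare Example \ref{ex:weighted} with the statements of \cite{JW}.

The function $1/g_n\in F$ vanishes along $\{x_0=0\}$ to order $n$, which is prime to $p$. So this divisor is the pullback of a prime divisor on $X$. For $p\leq\binom{n+1}2+2$ there is therefore an effective Weil divisor $B$ with $K_X+B\equiv0$. If also $p>2n+1$, then $X$ satisfies all the hypotheses of \cite[Theorem 1.5]{JW}. But by Lemma \ref{lem:coords}, the ring $F\otimes_UUL$ is non-reduced for every intermediate field $U$ with $\trdeg(U/K)<n$. So the fibration asserted there does not exist. Such a prime exists for every $n\geq4$: take $p=11,13,17$ for $n=4,5,6$, and use Bertrand's postulate for $n\geq7$.

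Now let $n\geq2$ and $p\geq n+1$. The movable part of the system $\mf C$ of \cite{JW} is spanned by the images of $d\sigma$ and $d\tau$ in $\Omega_{Y/X}$, whose ratio is $g_1$. Its Stein factorisation is the curve whose function field $K_1$ is the algebraic closure of $K(g_1^p)$ in $F$. As $F\otimes_{K_1}K_1L$ is non-reduced, \cite[Theorem 1.1(4)]{JW} fails.

Finally, take a normal projective model $X_1$ of $F/K_1$ and the extension $K_1L/K_1$. The base change is non-reduced. However, $g_1$ is algebraic over $K_1$, so the system $\mf C$ for this base change has no movable part. Thus \cite[Theorem 1.1(3)]{JW} fails for general extensions of height one.
\end{example}

\begin{remark}
The case $L=K^{1/p}$ of \cite[Theorem 1.1(3)]{JW}, which is the one used in \cite{WZ}, is correct. Suppose that $\mf C$ has no movable part, and choose a $p$-basis of $FL/F$ inside $L$. The partial derivatives of any $x\in L$ are ratios of sections defining $\mf C$, so they are algebraic over $K$. Their $p$-th powers lie in $F$, and hence in $K$. Thus $L$ is stable under these derivatives, all coordinates lie in $L\cap F=K$, and $X\otimes_KL$ is reduced by Lemma \ref{lem:coords}.
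\end{remark}

\end{document}
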